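# Diffeomorphism finiteness at the critical curvature exponent without Ricci bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that closed $n$-manifolds with noncollapsed balls and bounded $\int|\mathrm{Rm}|^{n/2}$ have finitely many diffeomorphism types. No Ricci bound, Sobolev inequality or upper volume bound is assumed, and the topological complexity is at most linear in $\int|\mathrm{Rm}|^{n/2}$. This removes the Ricci hypothesis from the theorems of Anderson–Cheeger and Jiang–Wei, answering a question of M.-C. Lee and T.-K. Lee. It also removes the Bach-flat hypothesis from the conformal finiteness theorem of Chang–Qing–Yang.

## 1. Introduction

Manifolds are smooth, connected and of dimension $n\ge3$.

### Previous results

Cheeger [Ch] proved diffeomorphism finiteness under bounds on sectional curvature and diameter and a lower bound on volume. For the scale-invariant energy $\int|\mathrm{Rm}|^{n/2}$, the best results known to me are the following.

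* Anderson and Cheeger [AC] proved finiteness when $|\mathrm{Ric}|\le n-1$, $\mathrm{vol}\ge v$, $\mathrm{diam}\le D$ and the energy is bounded.
* Jiang and Wei [JW] removed the upper Ricci bound. For manifolds noncollapsed at all scales, they note that an $L^p$ bound on $\mathrm{Ric}_-$ with $p>n/2$ suffices.
* Without a Ricci bound, Streets [St] proved finiteness for noncollapsed four-manifolds with bounded volume and *small* energy. Chang, Qing and Yang [CQY], building on Tian–Viaclovsky [TV], treated large energy for *Bach-flat* four-manifolds.
* Lee and Lee [LL] assumed bounds on the energy, Sobolev constant, diameter and upper volume growth. They proved that limit spaces are topological manifolds away from finitely many points. They asked whether the Jiang–Wei theorem extends to the case without a Ricci assumption.

### New results

For a closed manifold $M$, let $\mathcal V(M)$ be the infimum of the volumes of metrics with $|\sec|\le1$ and $\mathrm{inj}\ge1$. By Cheeger's theorem [Ch, Pt], a bound on $\mathcal V(M)$ leaves finitely many diffeomorphism types.

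**Main Theorem.** *Let $(M^n,g)$ be closed, let $\kappa>0$, and let $\mu$ be a measure with continuous density such that $\mu\ge|\mathrm{Rm}|^{n/2}dV$. Suppose that for all $x\in M$ and $r>0$,*
$$\mu(B(x,r))\le\kappa\quad\Longrightarrow\quad \mathrm{vol}\,B(x,r)\ge\kappa r^n.\tag{NC}$$
*Then $\mathcal V(M)\le C(n,\kappa)\,\mu(M)$.*

**Corollary A.** *Let $(M^n,g)$ be closed.*

1. *If $\mathrm{vol}\,B(x,r)\ge vr^n$ for all $x$ and all $r\le\operatorname{diam}M$, then $\mathcal V(M)\le C(n,v)\big(1+\int|\mathrm{Rm}|^{n/2}\big)$.*
2. *If $\mathrm{vol}\,B(x,r)\ge vr^n$ for all $x$ and all $r\le1$, then $\mathcal V(M)\le C(n,v)\big(\mathrm{vol}\,M+\int|\mathrm{Rm}|^{n/2}\big)$.*

By Bishop–Gromov, part 1 contains the finiteness theorems of [AC] and [JW]. Since a Sobolev inequality implies noncollapsing, it also covers the class studied in [LL] and answers their question. The linear bound in part 2 is optimal up to the constant, as one sees from a metric almost realizing $\mathcal V(M)$. Products of lens spaces with tori show that noncollapsing is needed.

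**Corollary B.** *If $(M^n,g)$ is closed with Yamabe constant $Y(M,[g])\ge y>0$, then $\mathcal V(M)\le C(n,y)\int|\mathrm{Rm}|^{n/2}$. If $n=4$, then*
$$\mathcal V(M)\le C(y)\Big(1+\int|W|^2+\max(0,-\chi(M))\Big).$$
*In particular, closed four-manifolds with $Y>0$, $\int|W|^2\le\Lambda$ and $\int\sigma_2\ge a_0>0$ have finitely many diffeomorphism types.*

Here $W$ is the Weyl tensor and $\sigma_2=\frac1{24}\mathrm{Scal}^2-\frac12|\mathring{\mathrm{Ric}}|^2$. The last assertion is [CQY, Theorem B] without Bach-flatness.

**Corollary C.** *If a closed $M^n$ is immersed in a Euclidean space of any dimension, then $\mathcal V(M)\le C(n)\int|\mathrm{II}|^n$.*

**Corollary D.** *There is $\varepsilon(n,v)>0$ with the following property. A complete noncompact $n$-manifold with $\mathrm{vol}\,B(x,r)\ge vr^n$ for all $x,r$ and with $\|\mathrm{Rm}\|_{L^{n/2}}\le\varepsilon$ is diffeomorphic to $\mathbb R^n$.*

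Corollary D removes the upper volume growth assumption from the gap theorem of [LL], which answers a second question asked there.

### Method and credit

The starting point is the idea of E. Chen [C]. Perelman's entropy carries a Sobolev inequality along the Ricci flow, as in work of R. Ye and Q. S. Zhang. That inequality keeps the $L^{n/2}$ curvature small, and this smallness in turn absorbs the scalar curvature term in the entropy. Local versions appear in [CCL, CHL, LL].

In §2 we show that this loop *improves* the Sobolev constant, so the Sobolev hypothesis can be dropped. Our distance estimate there is related to the tubular averaging of [St]. In §3 we smooth at a variable scale by a conformal change, a device used in related ways in [Ho, CHL].

The decomposition into bodies and necks goes back to [AC]. Without a Ricci bound there is no volume monotonicity to produce it. In §§4–5 we use instead a flux identity, which counts the part of $M$ that is not a neck. In §6 we shorten the necks.

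### Standard tools

Put $q=2n/(n-2)$ and $Q_h(\varphi)=\int(|\nabla\varphi|^2+\varphi^2)\,dV_h$. Let $A(h)$ be the best constant in $\|\varphi\|_q^2\le A\,Q_h(\varphi)$. On closed manifolds we use the following facts.

* **(T1)** The Ricci flow continues while its curvature is bounded. If $|\mathrm{Rm}|\le1/t$, then $|\nabla^j\mathrm{Rm}|\le C(n,j)t^{-1-j/2}$ (Shi's estimates), and $d_t(x,y)+C(n)\sqrt t$ is nondecreasing [Ha].
* **(T2)** Let $\mathcal W(h,a)$ be the infimum, over $\|\varphi\|_2=1$, of
$$\int\big[a(4|\nabla\varphi|^2+\mathrm{Scal}\,\varphi^2)-\varphi^2\log\varphi^2\big]dV_h-\tfrac n2\log a .$$
Along the Ricci flow, $\mathcal W(h(t),a)\ge\mathcal W(h(0),a+t)$ [Pe].
* **(T3)** The Nash inequality $\|\varphi\|_2^{2+4/n}\le A\,Q_h(\varphi)\|\varphi\|_1^{4/n}$ implies $A(h)\le C(n)A$ [BCLS].

We also use the injectivity radius estimate of [CGT] and Cheeger–Gromov compactness.

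## 2. Ricci flow from a noncollapsed metric

Write $m=3n/4$ and $P=5n^2$. A subscript $t$ on a distance, ball or volume refers to $h(t)$.

**Theorem 1.** *Given $n$ and $v$, there are positive constants $\delta_0,\iota,C,C_j$ with the following property. Let $(M,h)$ be closed, let $0<\delta\le\delta_0$, and suppose that for all $x$,*
$$\mathrm{vol}\,B(x,r)\ge vr^n\quad(r\le1),\qquad\|\mathrm{Rm}\|_{L^{n/2}(B(x,1))}\le\delta^2.\tag{1}$$
*Then the Ricci flow $h(t)$ with $h(0)=h$ exists on $[0,1]$, and:*

* **(a)** *$h(1)$ has $\mathrm{inj}\ge\iota$ and $|\nabla^j\mathrm{Rm}|\le C_j$ for all $j\ge 0$.*
* **(b)** *$|d_1-d_0|\le C\delta$ whenever $\min(d_0,d_1)\le10$. Each $h$-ball of radius $10$ has volume at most $C$ and is covered by $C$ balls of radius $1/10$.*
* **(c)** *There is a function $K\ge1$ with $K^{-1}h\le h(1)\le Kh$ and $\int_{B_0(x,3)}(K^P-1)\,dV_0\le C\delta$ for all $x$.*
* **(d)** *If a function satisfies $|dF|+|\nabla^2F|\le1$ with respect to $h(1)$, then $\|dF\|_{L^n}+\|\nabla^2F\|_{L^{n/2}}\le C$ with respect to $h$ on each $B_0(x,3)$.*
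* **(e)** *$|\mathrm{Rm}|^m(x,1)\le C\big(\int_{B_0(x,R)}|\mathrm{Rm}_h|^{n/2}dV_0+e^{-R}\big)$ for all $x$ and $R>0$.*
* **(f)** *$A(h)\le C$.*

*Proof.* We first assume also that $A(h)\le A$. Until Step 5, $\delta_0$ may depend on $A$, but the constants written $C$ or $c$ depend only on $n$ and $v$. All hypotheses persist when $h$ is scaled up.

Let $T\le1$ be maximal such that the flow exists on $[0,T]$ and, for all $x$ and $t\le T$,
$$t|\mathrm{Rm}|\le\delta,\qquad \mathrm{vol}_tB_t(x,\sqrt t)\ge2^{-n-2}v\,t^{n/2},\qquad\int_{B_t(x,\sqrt T)}|\mathrm{Rm}|^{n/2}dV_t\le\delta^m.\tag{2}$$
Since $M$ is closed, $T>0$. Rescale so that $T=1$. Steps 1–3 improve by a factor of two the first two bounds at the final time, and the third bound at all times. By continuity, the original $T$ must then equal $1$.

**Step 1: distances and volumes.** By (2), (T1) and [CGT], the metric $t^{-1}h(t)$ has bounded geometry of all orders. This gives (a). In its normal coordinates, apply the Gagliardo–Nirenberg inequality $\|S\|_{C^1}\le C\|S\|_{C^7}^{1/3}\|S\|_{L^{n/2}}^{2/3}$ to the curvature. We obtain
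$$\big(t|\mathrm{Rm}|+t^{3/2}|\nabla\mathrm{Rm}|\big)^m(z,t)\le C\int_{B_t(z,\sqrt t/2)}|\mathrm{Rm}|^{n/2}dV_t.\tag{3}$$

Let $\gamma$ be a unit-speed minimizing $h(t)$-geodesic of length at most $20$. A given point lies in $B_t(\gamma(s),\sqrt t/2)$ only for a set of $s$ of measure at most $\sqrt t$. The union of these balls is covered by $C$ unit balls. Integrating (3) therefore gives $\int_\gamma(t|\mathrm{Rm}|)^m\le C\sqrt t\,\delta^m$. By Hölder's inequality,
$$\int_\gamma|\mathrm{Rm}|\le C\delta\,t^{-1+1/(2m)}.$$
This bounds $|\partial_td_t|$ while $d_t\le20$, and it is integrable in $t$. Hence, for $s,t\in[0,1]$,
$$|d_t-d_s|\le C\delta\quad\text{whenever }\min(d_t,d_s)\le10.\tag{4}$$

By (4) and Bishop–Gromov at time $1$, a $\frac1{10}$-separated subset of any $B_t(x,10)$ has at most $C$ points.

For $\Omega\subset B_0(x,10)$, Hölder's inequality now gives $|\frac d{dt}\mathrm{vol}_t\Omega|\le C\delta(\mathrm{vol}_t\Omega)^{1-2/n}$. Thus
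$$|(\mathrm{vol}_t\Omega)^{2/n}-(\mathrm{vol}_s\Omega)^{2/n}|\le C\delta.\tag{5}$$
This proves (b). Also $\mathrm{vol}_1B_1(x,1)\ge\mathrm{vol}_1B_0(x,\frac12)\ge2^{-n-1}v$, which improves the second bound in (2).

**Step 2: the Sobolev constant along the flow.** Write $A_t=A(h(t))$ and $Q_t=Q_{h(t)}$. By the covering bound, there are functions $\chi_\alpha$ supported in unit $h(t)$-balls with $\sum\chi_\alpha^2=1$ and $\sum|\nabla\chi_\alpha|^2\le C$. Applying the Hölder and Sobolev inequalities to each $\chi_\alpha\varphi$ gives
$$\int|\mathrm{Rm}|\varphi^2dV_t\le C\delta A_t\,Q_t(\varphi).\tag{6}$$
So $|\int\mathrm{Scal}\,\varphi^2|\le Q_t(\varphi)$ whenever $\delta A_t$ is small.

Let $\|\varphi\|_2=1$. At time $0$, Jensen's inequality gives
$$\int\varphi^2\log\varphi^2\le\tfrac n2\log\big(AQ_0(\varphi)\big)\le aQ_0(\varphi)-\tfrac n2\log a+C(n,A).$$
Hence $\mathcal W(h,a)\ge-C(n,A)$ for $a\le2$. By (T2), at any time when $\delta A_t$ is small,
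$$\int\varphi^2\log\varphi^2\,dV_t\le5aQ_t(\varphi)-\tfrac n2\log a+C(n,A)\qquad(a\le1).$$
Take $a=1/Q_t(\varphi)$ and use $\int\varphi^2\log\varphi^2\ge-2\log\|\varphi\|_1$, which is again Jensen's inequality. The result is a Nash inequality, so (T3) gives $A_t\le A'$ for some $A'=A'(n,A)\ge A$. Since $A_t$ is continuous, $A_t\le A'$ on all of $[0,1]$ once $2\delta A'$ is small.

**Step 3: the energy.** By Step 1, $B_0(x,R)$ is covered by $Ce^{\lambda R}$ unit balls, for some $\lambda=\lambda(n,v)\ge1$. Put
$$\omega=\exp\big(-\lambda(d_t(x,\cdot)+C(n)\sqrt t)\big).$$
Then $\partial_t\omega\le0$ and $|\nabla\omega|\le\lambda\omega$ almost everywhere.

For $b>0$, the function $U=(|\mathrm{Rm}|^2+b^2)^{1/2}$ satisfies $\partial_tU\le\Delta U+C|\mathrm{Rm}|U$. Put $\varphi=\omega U^{n/4}$. Since $n/2>1$, integration by parts gives
$$\frac d{dt}\int\varphi^2dV_t\le-c\int|\nabla\varphi|^2+C\int\varphi^2+C\int|\mathrm{Rm}|\varphi^2 .$$
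By (6), the right side is at most $C\int\varphi^2$ when $\delta A'$ is small. Integrate in time and let $b\to0$. For every $R\ge0$ we get
$$\int_{B_t(x,1)}|\mathrm{Rm}|^{n/2}dV_t\le C\int_{B_0(x,R)}|\mathrm{Rm}_h|^{n/2}dV_0+C\delta^ne^{-R}.\tag{7}$$
With $R=0$, the right side is $C\delta^n\le\delta^m/2$. Then (3) gives $t|\mathrm{Rm}|\le C\delta^{4/3}\le\delta/2$. This closes the continuity argument. Statement (e) follows from (3) and (7).

**Step 4: comparison of the metrics.** Put $G_t=c_n\int_t^1|\mathrm{Rm}|\,ds$, where $2|\mathrm{Ric}|\le c_n|\mathrm{Rm}|$, and put $K=e^{G_0}$. Then $K^{-1}h(s)\le h(t)\le Kh(s)$ for all $s,t$. For small $\delta$ we have $e^{PG_t}\le t^{-1/2}$. With $B=B_0(x,3)$, it follows that
$$\Big|\frac d{dt}\int_B(e^{PG_t}-1)\,dV_t\Big|\le Ct^{-1/2}\int_B|\mathrm{Rm}|\,dV_t\le C\delta t^{-1/2}.$$
Integrating from $1$ to $0$ proves (c).

Integrating (3) over $B$ gives $\|\nabla\mathrm{Rm}\|_{L^m(B,dV_t)}\le Ct^{-3/2+n/(2m)}=Ct^{-5/6}$. For $F$ as in (d), the evolution of the connection gives
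$$|dF|_h\le K,\qquad|\nabla_h^2F|_h\le K+CK^2\int_0^1|\nabla\mathrm{Rm}|\,dt .$$
Since $K^{-n/2}dV_t\le dV_0\le K^{n/2}dV_t$, Hölder's inequality and (c) give
$$\|K^2\nabla\mathrm{Rm}\|_{L^{n/2}(B,dV_0)}\le\|K^3\|_{L^{3n/2}(B,dV_t)}\|\nabla\mathrm{Rm}\|_{L^m(B,dV_t)}\le Ct^{-5/6}.$$
This is integrable in $t$, which proves (d).

**Step 5: self-improvement.** On $B'=B_1(x,\iota/2)$, the metric $h(1)$ satisfies the Sobolev–Poincaré inequality
$$\inf_{b\in\mathbb R}\|\varphi-b\|_{2n/(n-1)}\le C\|d\varphi\|_{2n/(n+1)}.$$
By (c), $\|K^{1/2+n/4}\|_{L^{2n}(B',dV_1)}\le C$. Hölder's inequality on each side therefore gives, for the *initial* metric,
$$\inf_b\int_{B'}(\varphi-b)^2dV_0\le C\int_{B'}|d\varphi|_h^2\,dV_0 .$$
Moreover $\mathrm{vol}_0B'\ge c$ by (5). Summing over a cover with bounded overlap, we get $\|\varphi\|_2^2\le C\|d\varphi\|_2^2+C\|\varphi\|_1^2$ for $h$.

The same inequality holds for $t^{-1}h$ whenever $0<t\le1$. That is,
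$$\|\varphi\|_2^2\le Ct\|d\varphi\|_2^2+Ct^{-n/2}\|\varphi\|_1^2 .$$
Choosing $t=\|\varphi\|_2^2/(2CQ_h(\varphi))$ gives a Nash inequality. Hence $A(h)\le A_0(n,v)$, a bound *independent of $A$*.

Finally we remove the assumption on $A(h)$. Every closed manifold satisfies $\|\varphi\|_q^2\le C(n)\|d\varphi\|_2^2+C(h)\|\varphi\|_2^2$. After enlarging $A_0$, we therefore have $A(4^jh)\le A_0$ for large $j$. Fix the $\delta_0$ that corresponds to $A=4A_0$. If $A(4^jh)\le A_0$ with $j\ge1$, then $A(4^{j-1}h)\le4A_0$ by scaling. What we have just proved improves this to $A(4^{j-1}h)\le A_0$. Descending to $j=0$ proves (f) and the theorem. ∎

## 3. Smoothing at a variable scale

**Proposition 2.** *Given $n$ and $\kappa$, there are $\eta_0,C>0$ with the following property. Let $(M,g)$ be closed, let $0<\eta\le\eta_0$, and let $\sigma>0$ be $\eta$-Lipschitz. Suppose that for all $x$,*
$$\mathrm{vol}\,B(x,r)\ge\kappa r^n\quad(r\le2\sigma(x)),\qquad\|\mathrm{Rm}\|_{L^{n/2}(B(x,2\sigma(x)))}\le\eta .$$
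*Then there is a smooth $f$ with $|f+\log\sigma|\le C\eta$ such that $h=e^{2f}g$ satisfies (1) with $v=4^{-n}\kappa$ and $\delta^2=C\eta\le\delta_0^2$. If $\sigma$ is constant on $B(x,10\sigma(x))$, then $f(x)=-\log\sigma(x)$.*

*Proof.* Put $\sigma_k=\min(\sigma,2^k)$. We construct $f_k$ and $h_k=e^{2f_k}g$ inductively so that
$$|f_k+\log\sigma_k|\le\tfrac1{10},\qquad\|df_k\|_{L^n}\le1,\qquad\|\mathrm{Rm}_{h_k}\|_{L^{n/2}}\le\delta_0^2,\tag{8}$$
where the norms are taken on unit $h_k$-balls.

The first condition implies, for $r\le3$,
$$B_g(x,r\sigma_k(x)/2)\subset B_{h_k}(x,r)\subset B_g(x,2r\sigma_k(x)).$$
So $h_k$ satisfies the volume bound in (1) with $v=4^{-n}\kappa$. For very negative $k$, the function $\sigma_k$ is constant, and $f_k=-\log\sigma_k$ satisfies (8).

Given $f_k$, apply Theorem 1 to $h_k$. By (a), there is a partition of unity $\{\chi_\alpha\}$ subordinate to unit $h_k(1)$-balls with centres $x_\alpha$, with bounded overlap and two bounded derivatives. Put
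$$f_{k+1}=-\sum_\alpha\chi_\alpha\log\sigma_{k+1}(x_\alpha).$$
The function $\log\sigma_{k+1}$ is $2\eta$-Lipschitz for $h_k$. By (b), it oscillates by at most $C\eta$ on each of these balls. Thus, with respect to $h_k(1)$,
$$|f_{k+1}+\log\sigma_{k+1}|+|df_{k+1}|+|\nabla^2f_{k+1}|\le C\eta .$$

We now use (d) and the identity $\nabla^2_gf_{k+1}=\nabla^2_{h_k}f_{k+1}+df_k*df_{k+1}$. The $L^n$ norm of a one-form and the $L^{n/2}$ norm of a covariant two-tensor are conformally invariant. Hence, on $h_k$-balls of radius $3$,
$$\|df_{k+1}\|_{L^n}+\|\nabla_g^2f_{k+1}\|_{L^{n/2}}\le C\eta .$$
Each unit $h_{k+1}$-ball lies in such a ball. Also
$$|\mathrm{Rm}_{e^{2f}g}|^{n/2}dV_{e^{2f}g}\le C\big(|\mathrm{Rm}_g|+|\nabla_g^2f|+|df|^2\big)^{n/2}dV_g .$$
So at stage $k+1$ all three quantities in (8) are at most $C\eta$, with $C$ independent of $k$. For small $\eta_0$ this closes the induction.

Take $f=f_k$ with $k$ so large that $\sigma_k=\sigma$. The last assertion follows from the formula for $f_k$. ∎

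## 4. The energy scale and flat limits

From now on $(M,g,\mu)$ is as in the Main Theorem. Letting $r\to\infty$ in (NC) shows that $\mu(M)>\kappa$.

We use two small constants, $\eta\le\min(\eta_0,\frac1{100})$ and $\tau\le\frac1{100}$. They are fixed in §6, in that order, in terms of $n$ and $\kappa$ only. Sections 4 and 5 are valid for any such choice, and their constants may depend on it.

### The scale function

Put $\varepsilon=\min(\kappa,\eta^{n/2})$. Let $r(x)$ be the largest radius with $\mu(B(x,r(x)))=\varepsilon$.

Choose disjoint balls $B(p_a,r_a)$ with $r_a=r(p_a)$ successively, each with radius at most twice the infimum of the radii still available. The process stops after $N\le\mu(M)/\varepsilon$ steps. Each $B(x,r(x))$ meets a chosen ball with $r_a\le2r(x)$. Hence
$$\rho(x):=\min_a\big(r_a+d(x,p_a)\big)\le5r(x).$$

The function $\rho$ is $1$-Lipschitz. It decreases at unit rate along a minimizing geodesic from $x$ to a point $p_a$ realizing the minimum. In particular $|\nabla\rho|=1$ almost everywhere. Put
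$$w=\rho^{-2}g,\qquad u=\log\rho .$$
Then $w$ is a continuous Riemannian metric, and $|\nabla u|_w=1$ almost everywhere. Rescaling $g$ leaves $w$ unchanged and adds a constant to $u$.

Proposition 2 applies with $\sigma=\eta\rho$. It gives a metric $h$, satisfying the hypotheses of Theorem 1, with
$$e^{-C\eta}\eta^{-2}w\le h\le e^{C\eta}\eta^{-2}w,\qquad C=C(n,\kappa).\tag{9}$$
By Theorem 1(b), we have the following **packing bound**: for all $r,r'>0$, a $w$-ball of radius $r$ has $w$-volume at most $C(r)$ and contains at most $C(r,r')$ points of any $r'$-separated set.

For a Lipschitz function $\varphi$, define the **flux**
$$D(\varphi)=\int\langle\nabla\varphi,\nabla u\rangle_w\,dV_w=\int\langle\nabla\varphi,\nabla\rho\rangle_g\,\rho^{1-n}dV_g .$$
Clearly $D(1)=0$ and $|D(\varphi)|\le\mathrm{Lip}_w(\varphi)\,\mathrm{vol}_w(\operatorname{supp}\varphi)$.

Call $x$ **$L$-regular** if $B_w(x,L)$ contains no $p_a$ and has $\mu$-measure at most $1/L$.

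### Flat models

A **model** is a connected flat $n$-manifold $(Y,g)$, not necessarily complete, with a $1$-Lipschitz function $\rho>0$ such that:

* the metric $w=\rho^{-2}g$ is complete;
* from each $y$ there starts a unit-speed geodesic $\gamma:[0,\rho(y))\to Y$ with $\rho(\gamma(t))=\rho(y)-t$;
* $\mathrm{vol}\,B(y,r)\ge\kappa r^n$ for $r\le\rho(y)/10$.

On a model, $u$ and $D(\varphi)$ are defined as above, for compactly supported $\varphi$.

**Lemma 3.** *Let $(M_i,g_i,\mu_i)$ be as above, with the same $n,\kappa,\eta$. Let $x_i\in M_i$ be $L_i$-regular with $L_i\to\infty$, and scale so that $\rho_i(x_i)=1$. After passing to a subsequence, there are a pointed model $(Y,y_0)$ and embeddings of an exhaustion of $Y$ into the $M_i$, sending $y_0$ to $x_i$, such that:*

1. *The images contain $w_i$-balls about $x_i$ whose radii tend to infinity.*
2. *Under these embeddings, $\rho_i\to\rho$ and $d_{w_i}\to d_w$ locally uniformly, and $dV_{w_i}\to dV_w$ in $L^1_{\rm loc}$.*
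3. *If the $\varphi_i$ are uniformly $w_i$-Lipschitz and supported in $B_{w_i}(x_i,r)$ for a fixed $r$, then a subsequence converges uniformly to some $\varphi$, and $D(\varphi_i)\to D(\varphi)$.*

*Proof.* Put $\eta_i=1/\log L_i$, $s_i=\eta_i^2$, $R_i=\frac12\log(1/\eta_i)$ and $U_i=B_{w_i}(x_i,R_i)$. On $U_i$ we have $\rho_i\ge\sqrt{\eta_i}$, which is much larger than $\eta_i$.

Apply Proposition 2 with $\eta_i$ in place of $\eta$ and with
$$\sigma_i=\max\big(s_i-\eta_i\,d_{g_i}(\cdot,U_i),\ s_i'\big).$$
Here $s_i'\in(0,s_i)$ is so small that all balls of radius at most $2s_i'$ satisfy the hypotheses. Where $\sigma_i>s_i'$, the relevant balls lie in $B_{w_i}(x_i,R_i+1)$, so the hypotheses follow from regularity and (NC).

Let $h_i$ be the resulting metric, and put $\hat g_i=s_i^2h_i(1)$. On $B_{w_i}(x_i,R_i-\frac12)$ we have $h_i=s_i^{-2}g_i$.

*Curvature.* Theorem 1(e) with $R=1/\eta_i$ gives $|\mathrm{Rm}_{h_i(1)}|^m\le Ce^{-1/\eta_i}$ on $B_{w_i}(x_i,R_i-1)$. This is smaller than every power of $s_i$. By interpolation with (a), the curvature of $\hat g_i$ and all its derivatives tend to zero on $B_{w_i}(x_i,R_i-2)$.

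*Distances.* Cut a curve into pieces of length $s_i$, and apply Theorem 1(b) to each piece, with $\delta=\delta_i\to0$. On bounded $w_i$-balls, $\rho_i$ varies by a factor $1+o(1)$ along each piece. So the distances of $w_i$ and $\rho_i^{-2}\hat g_i$ differ by $o(1)$ there. The same holds locally for $g_i$ and $\hat g_i$.

*Volumes.* By Bishop–Gromov for $\hat g_i$, a ball $B(y,\rho_i(y)/10)$ in this region is covered by $C(\rho_i(y)/s_i)^n$ balls of radius $s_i$. Summing Theorem 1(c) and using the packing bound gives, for each fixed $r$,
$$K_i^{-1}g_i\le\hat g_i\le K_ig_i,\qquad\int_{B_{w_i}(x_i,r)}(K_i^P-1)\,dV_{g_i}\to0.\tag{10}$$
Thus the volume lower bounds from (NC) pass to $\hat g_i$, up to $o(1)$.

By [CGT], local Cheeger–Gromov compactness and Arzelà–Ascoli, we obtain a flat limit $(Y,g)$ of the $\hat g_i$ and a $1$-Lipschitz limit $\rho$ of the $\rho_i$. Assertions 1 and 2 hold, and closed $w$-balls in $Y$ are compact.

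A descending geodesic from $y$ in $M_i$ has $w_i$-length $\log(\rho_i(y)/\rho')$ when $\rho_i$ has dropped to $\rho'$. It can stop only at some $p_a$, and these points lie outside $B_{w_i}(x_i,L_i)$. So these geodesics subconverge to $1$-Lipschitz curves along which $\rho$ decreases to $0$ at unit rate. Such curves are geodesics. Hence $Y$ is a model.

For assertion 3, uniform subconvergence follows from assertion 2. By (10), $d\varphi_i$ and $d\rho_i$ are bounded in $L^4_{\rm loc}$, so they converge weakly to $d\varphi$ and $d\rho$. Also by (10), $|d\rho_i|_g\to1=|d\rho|_g$ in $L^4_{\rm loc}$. Uniform convexity then gives $d\rho_i\to d\rho$ strongly in $L^4_{\rm loc}$. Finally, (10) gives $g_i^{-1}dV_{g_i}\to g^{-1}dV_g$ in $L^2_{\rm loc}$. Therefore $D(\varphi_i)\to D(\varphi)$. ∎

Let $\mathcal S$ be the set of isometry classes of space forms $S^{n-1}/\Gamma$ with $|\Gamma|\le20^n\omega_n/\kappa$, where $\omega_n$ is the volume of the Euclidean unit ball. This set is finite and does not depend on $\eta$.

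**Lemma 4.** *On a model, $D(\varphi)\ge0$ for all $\varphi\ge0$. If $D\equiv0$, then $(Y,w)$ is a cylinder $(\mathbb R\times\Sigma,\,ds^2+g_\Sigma)$ with $\Sigma\in\mathcal S$ and $u=s$.*

*Proof.* Fix $y$, a descending geodesic $\gamma$ from $y$, and $0<t<\rho(y)$. Develop a thin tube around $\gamma|_{[0,t]}$ into $\mathbb R^n$. For $z$ near $y$,
$$\rho(z)\le\rho(y)-t+|z-\gamma(t)|,$$
with equality at $z=y$. So $\rho$ is locally semiconcave. Letting $t\to\rho(y)$ gives
$$\nabla^2\rho\le\rho^{-1}(g-d\rho\otimes d\rho)\quad\text{almost everywhere}.\tag{11}$$
The singular part of $\Delta\rho$ is nonpositive. Thus, as a measure,
$$\operatorname{div}(\rho^{1-n}\nabla\rho)=\rho^{1-n}\big(\Delta\rho-(n-1)/\rho\big)\le0 .$$
This is the first assertion.

If $D\equiv0$, then $\rho^{2-n}$ is harmonic. So $\rho$ is smooth and equality holds in (11), which means $\nabla^2(\rho^2/2)=g$. The field $\rho\nabla\rho$ has unit $w$-length, so it is complete. Its flow gives $g=d\rho^2+\rho^2g_\Sigma$ on $(0,\infty)\times\Sigma$, where $\Sigma=\{\rho=1\}$ is complete and connected.

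Flatness forces $\Sigma$ to have curvature $1$. Since $n-1\ge2$, we have $\Sigma=S^{n-1}/\Gamma$. Finally, $\kappa10^{-n}\le\mathrm{vol}\{\rho<2\}=2^n\omega_n/|\Gamma|$. ∎

**Lemma 5.** *Given $r,\theta>0$, there is $L$ with the following property. If $x$ is $L$-regular and $\varphi\ge0$ is supported in $B_w(x,r)$ with $\mathrm{Lip}_w\varphi\le r$, then $D(\varphi)\ge-\theta$.*

*Proof.* Otherwise Lemma 3 produces a model and a function $\varphi\ge0$ with $D(\varphi)\le-\theta$. This contradicts Lemma 4. ∎

## 5. Counting the part that is not a neck

In this section, distances, balls and volumes in $M$ refer to $w$.

Call $x$ a **neck point** if there are $\Sigma\in\mathcal S$ and a Borel map, called a chart,
$$F:[u(x)-100,\,u(x)+100]\times\Sigma\to M$$
with three properties: it distorts distances by at most $\tau$; $|u\circ F-s|\le\tau$; and every point of $B(x,90)$ is within $\tau$ of its image.

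Since $\operatorname{diam}\Sigma\le\pi$, a neck point $x$ satisfies
$$d(x,y)<90\ \Longrightarrow\ d(x,y)<|u(x)-u(y)|+4.\tag{12}$$
Moreover, $u$ takes every value of $[u(x)-1,u(x)+1]$ on $B(x,5)$. To see this, apply the intermediate value theorem along shortest paths from $x$ to points $F(u(x)\pm2,\cdot)$, and then use (12).

Put $\beta_{x,R}=(R-d(x,\cdot))_+$.

**Lemma 6.** *There are $R,c,L_0>0$ such that $D(\beta_{x,R})\ge c$ whenever $x$ is $L_0$-regular and is not a neck point.*

*Proof.* Suppose not. Choose $L_i\ge i$ so that Lemma 5 holds with $r=i+2$ and $\theta=1/i$. Then there are $L_i$-regular points $x_i$, none of them a neck point, with $D(\beta_{x_i,i})<1/i$.

For fixed $R\le i$, apply Lemma 5 to $\beta_{x_i,i}-\beta_{x_i,R}\ge0$. This gives $D(\beta_{x_i,R})<2/i$. In a limit model, $D$ is a nonnegative measure with $D(\beta_{y_0,R})=0$ for every $R$. So $D\equiv0$, and the model is a cylinder by Lemma 4. For large $i$, the embeddings of Lemma 3 are then charts at $x_i$, a contradiction. ∎

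### Chains of necks

For a neck point $x$ with $u(x)=j\in\mathbb Z$, put
$$S(x)=B(x,10)\cap\{|u-j|<1\},\qquad\psi_x=(1-|u-j|)\,\mathbf 1_{S(x)} .$$
By (12), $S(x)\subset B(x,5)$. Hence $\psi_x$ is $1$-Lipschitz.

A **chain** $\mathcal C$ is a sequence of neck points $x_a,\dots,x_b$ with $u(x_j)=j$ and $d(x_j,x_{j+1})<5$. The upper half $S(x_j)\cap\{u>j\}$ equals the lower half $S(x_{j+1})\cap\{u<j+1\}$. Put
$$T_{\mathcal C}=\bigcup_jS(x_j),\qquad\psi_{\mathcal C}=\sum_j\psi_{x_j}.$$
Then $0\le\psi_{\mathcal C}\le1$, and $\psi_{\mathcal C}=1$ on $T_{\mathcal C}\cap\{a\le u\le b\}$. The boundary of $T_{\mathcal C}$ lies in $\{u=a-1\}\cup\{u=b+1\}$.

Let $V_j$ and $V_{j+1}$ be the volumes of the lower and upper halves of $S(x_j)$. Since $|\nabla u|=1$ almost everywhere,
$$D(\psi_{x_j})=V_j-V_{j+1},\qquad D(\psi_{\mathcal C})=V_a-V_{b+1}.\tag{13}$$

The next lemma says that the errors allowed by Lemma 5 do not accumulate along a chain.

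**Lemma 7.** *Given $\theta>0$, there is $L$ such that $D(\psi_{\mathcal C})\ge-\theta$ for every chain of $L$-regular points, whatever its length.*

*Proof.* Suppose there are chains of $L_i$-regular points, with $L_i\to\infty$ and $V_{b+1}-V_a>\theta$. The $V_j$ are uniformly bounded, so we may assume that $V_a$ and $V_{b+1}$ converge. Choose $V^*$ strictly between their limits and different from the volume of every $\Sigma\in\mathcal S$.

Let $k_i$ be the first index with $V_{k_i}\ge V^*$. By Lemma 5 and (13), $V_{j+1}-V_j\le\theta_i$ for all $j$, where $\theta_i\to0$. Hence $k_i-a\to\infty$, and
$$V^*-(k_i-j)\theta_i\le V_j<V^*\qquad(a\le j<k_i).$$
Choose integers $\ell_i\to\infty$ with $\ell_i\theta_i\to0$ and $2\ell_i\le k_i-a$. Put $j_i=k_i-\ell_i$. Then $V_{j_i+l}\to V^*$ for each fixed $l\in\mathbb Z$.

Take a limit model based at $x_{j_i}$. For fixed $J$, the function $\sum_{|l|\le J}\psi_{x_{j_i+l}}$ has bounded support and Lipschitz constant, and equals $1$ on $B(x_{j_i},J)$. By (13), its flux tends to $0$. So $D\equiv0$ on the model, which is therefore a cylinder over some $\Sigma\in\mathcal S$. Convergence of volumes gives $\mathrm{vol}\,\Sigma=\lim V_{j_i}=V^*$, a contradiction. ∎

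### The count

Fix $R,c,L_0$ from Lemma 6. Let $L\ge L_0$, to be chosen. Let $\mathcal B$ be the set of points that fail to be $L$-regular or fail to be neck points. It contains the $p_a$. Let $X$ be a maximal $1$-separated subset of $\mathcal B$. Below, constants are independent of $L$ unless this is indicated.

For each integer $j$, choose a maximal $10$-separated subset of
$$\{x:\ u(x)=j,\ d(x,\mathcal B)\ge R+10\},$$
and call its elements vertices. By (12), distinct vertices on one level are at least $90$ apart. Join two vertices on consecutive levels if their distance is less than $90$, and hence less than $5$.

Each vertex has at most one upper and one lower neighbour. So the vertices are partitioned into finitely many chains, and their sets $T_{\mathcal C}$ are disjoint. Put $\chi=1-\sum_{\mathcal C}\psi_{\mathcal C}$, so that $0\le\chi\le1$. We need three facts.

* **$\chi=1$ within distance $R$ of $\mathcal B$.** This holds because $S(x)\subset B(x,5)$.
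* **$\chi(y)=0$ if $d(y,\mathcal B)\ge R+20$.** Let $j=\lfloor u(y)\rfloor$. There are points of levels $j$ and $j+1$ within $5$ of $y$. Hence there are vertices $x,x'$ of these levels within $15$ of $y$. By (12) they are within $5$ of $y$, so $\psi_x(y)+\psi_{x'}(y)=1$.
* **There are at most $C|X|$ chains.** By the same argument, a vertex at distance at least $R+20$ from $\mathcal B$ has both neighbours. So all ends of chains lie within $R+21$ of $X$. The vertices are $1$-separated, so the packing bound applies.

**Proposition 8.** *For a suitable $L$, we have $|X|\le C\mu(M)$.*

*Proof.* By the packing bound, $\sum_{x\in X}\beta_{x,R}\le C_1$ for some $C_1$. Therefore
$$\varphi=\chi-C_1^{-1}\sum_{x\in X}\beta_{x,R}$$
is nonnegative, $C$-Lipschitz, and supported within $R+21$ of $X$. Write $\varphi=\sum_{x\in X}\varphi_x$, where
$$\varphi_x=\varphi\,\frac{\beta_{x,R+30}}{\max\big(1,\sum_{x'\in X}\beta_{x',R+30}\big)} .$$
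Each $\varphi_x$ is nonnegative, $C$-Lipschitz, and supported in $B(x,R+31)$. Now
$$0=D(1)=\sum_{x\in X}\big(C_1^{-1}D(\beta_{x,R})+D(\varphi_x)\big)+\sum_{\mathcal C}D(\psi_{\mathcal C}).$$

Given $\theta>0$, take $L$ so large that Lemma 5 applies to the $\varphi_x$ and Lemma 7 applies to the chains. Let $X'\subset X$ be the set of points that are not $L$-regular.

A point of $X\setminus X'$ is not a neck point, so by Lemmas 5 and 6 it contributes at least $c/C_1-\theta$. A point of $X'$ contributes at least $-C$. Each chain contributes at least $-\theta$. Thus
$$(c/C_1)\,|X|\le C\theta\,|X|+C|X'| .$$
Fix $\theta$ small, and then fix $L$. We obtain $|X|\le C|X'|$.

For $x\in X'$, the ball $B(x,L)$ either contains some $p_a$ or has $\mu$-measure greater than $1/L$. These balls have overlap at most $C(L)$. Hence $|X'|\le C(L)\,(N+L\mu(M))$. Since $N\le\mu(M)/\varepsilon$, the proposition follows. ∎

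## 6. Proof of the Main Theorem

The metric $h(1)$, with $h$ as in (9), has bounded geometry. We will show that its long necks can be replaced by short ones. We need a standard consequence of Karcher's mollifier [K].

**Lemma 9.** *Fix bounds $\mathrm{inj}\ge\iota$ and $|\nabla^j\mathrm{Rm}|\le C_j$ for all $j\ge0$. There are $\xi,C>0$ with the following property. Let $Z$ and $Z'$ be complete $n$-manifolds with these bounds, and let $U\subset Z$ be open. Let $F$ be a Borel map from the $1$-neighbourhood of $U$ to $Z'$ such that*
$$|d(Fz,Fz')-d(z,z')|\le\xi\quad\text{whenever }d(z,z')\le2 .$$
*Then there is a smooth $G:U\to Z'$ with*
$$d(G,F)\le\tfrac1{100},\qquad\tfrac12g_Z\le G^*g_{Z'}\le2g_Z,\qquad\|G^*g_{Z'}\|_{C^2}\le C,$$
*and with $G(z)\ne G(z')$ whenever $0<d(z,z')\le\frac14$.*

*Proof.* Take a smooth radial probability density supported in $B(z,r)$. Let $G(z)$ be the centre of mass of its push-forward under $F$. Choose $r<10^{-3}$, depending only on the bounds, so that the same construction applied to the identity gives a map $G_0$ that is $C^1$-close to the identity and $1.1$-bi-Lipschitz.

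For $\xi\le r$ we have $d(G,F)\le2r$. The implicit function theorem bounds all derivatives of $G$ independently of $F$.

Suppose the remaining assertions fail near points $z_i$, with $\xi_i\to0$. Pass to pointed limits. The $F_i$ subconverge to a distance-preserving map $F$ on a unit ball. By Myers–Steenrod, $F$ is a smooth isometric embedding. The $G_i$ then converge smoothly to $F\circ G_0$ on the ball of radius $\frac12$, a contradiction. ∎

Fix a chain $x_a,\dots,x_b$ from §5 with $b-a\ge100$. Let $F_j$ be a chart at $x_j$, with cross-section $\Sigma_j$. Write $\Psi(\tau)$ for quantities that depend only on $\tau,n,\kappa$ and tend to $0$ with $\tau$.

**Aligning the charts.** Compose $F_{j+1}$ with an approximate inverse of $F_j$. This gives an approximate isometry from $[j-50,j+50]\times\Sigma_{j+1}$ onto $[j-50,j+50]\times\Sigma_j$. Its errors are $O(\tau)$, and it preserves $s$ up to $O(\tau)$.

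Any limit of such maps as $\tau\to0$ is an isometry preserving $s$, and so has the form $\mathrm{id}\times I$. Since $\mathcal S$ is finite, it follows for small $\tau$ that all the $\Sigma_j$ equal one $\Sigma$, and that each transition map is $\Psi(\tau)$-close to some $\mathrm{id}\times I$.

Compose the charts successively with such isometries. Then $F_j$ and $F_{j+1}$ are $\Psi(\tau)$-close on $[j-50,j+50]\times\Sigma$. No error accumulates, because each $F_j$ remains a chart. Define $F$ on $[a,b]\times\Sigma$ by $F=F_j$ on $[j,j+1)\times\Sigma$. Then $F$ is $\Psi(\tau)$-close to $F_j$ wherever $|s-j|\le10$.

**Embedding the neck.** Let $Z=(\mathbb R\times\Sigma,\,\eta^{-2}(ds^2+g_\Sigma))$ and $Z'=(M,h(1))$. Their geometry is bounded in terms of $n$ and $\kappa$ only, so the constant $\xi$ of Lemma 9 does not depend on $\eta$ or $\tau$.

By (9) and Theorem 1(b), $F$ distorts distances up to $2$ in $Z$ by at most
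$$C(n,\kappa)\sqrt\eta+\Psi(\tau)/\eta .$$
We now fix $\eta$, and then $\tau$, so that this is less than $\min(\xi,10^{-3})$. Lemma 9 gives a local diffeomorphism $G:(a+1,b-1)\times\Sigma\to M$ with $d_w(G,F)\le\eta/10$. In particular $|u\circ G-s|\le\frac1{10}$.

The map $G$ is injective. Indeed, if $G(z)=G(z')$, then $d_w(Fz,Fz')\le\eta/5$. So $|s(z)-s(z')|\le1$, and one chart approximates $F$ at both points. This gives $d_Z(z,z')\le\frac14$, and hence $z=z'$.

The image of $G$ lies in $T_{\mathcal C}$, so different chains have disjoint images.

Call $G([a+5,b-5]\times\Sigma)$ the **core** of the chain. It contains $T_{\mathcal C}\cap\{a+6\le u\le b-6\}$. To see this, note that any $y$ in the latter set is within $w$-distance $\frac1{10}$ of the core, by the density property of charts. On the boundary of the core, $u$ is within $\frac1{10}$ of $a+5$ or $b-5$. So a shortest path from $y$ to the core cannot meet that boundary, and $y$ lies in the core.

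Consequently, a point outside all cores either has $\chi>0$ or is within bounded distance of an end of a chain. This includes the points of chains with $b-a<100$. The complement of the cores therefore lies within $w$-distance $R+700$ of $X$. By (9) and Theorem 1(a), (b), its $h(1)$-volume is at most $C|X|$.

**Shortening.** On each embedded neck, replace $h(1)$ by
$$\zeta(s)\,G_*g_Z+(1-\zeta(s))\,h(1).$$
Here $0\le\zeta\le1$ has bounded derivatives, is supported in $(a+3,b-3)$, and equals $1$ on $[a+4,b-4]$. The core is now an exact product.

On the core, replace $ds^2$ by $\lambda(s)^2ds^2$, where $\lambda>0$ is smooth, equals $1$ near both ends, and has integral $1$. The core becomes an exact cylinder of length $\eta^{-1}$.

The result is a smooth metric on the same manifold $M$. By Lemma 9, its curvature is bounded and its unit balls have volume bounded below, in terms of $n$ and $\kappa$. By [CGT], its injectivity radius is bounded below. There are at most $C|X|$ cores, so its volume is at most $C|X|$. By Proposition 8, this is at most $C\mu(M)$. Rescaling by a constant gives $\mathcal V(M)\le C(n,\kappa)\mu(M)$. ∎

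## 7. Proofs of the corollaries

**Corollary A.** For part 1, take $\mu=(|\mathrm{Rm}|^{n/2}+1/\mathrm{vol}\,M)\,dV$ and $\kappa=\min(v,\frac12)$. A ball with $\mu\le\kappa$ is not all of $M$, so its radius is at most the diameter.

For part 2, take $\mu=(|\mathrm{Rm}|^{n/2}+1)\,dV$ and $\kappa=v/2$. A ball with $\mu\le\kappa$ has radius less than $1$. In both cases (NC) holds. ∎

For Corollaries B and C we recall a standard iteration. Suppose $\|\varphi\|_q^2\le A\|d\varphi\|_2^2$ for all Lipschitz $\varphi$ vanishing outside $B(x,r)$. Testing with $(s-d(x,\cdot))_+$ for $s\le r$ gives
$$\mathrm{vol}\,B(x,s)\ge\frac{s^2}{4A}\big(\mathrm{vol}\,B(x,s/2)\big)^{(n-2)/n}.$$
Iterating yields $\mathrm{vol}\,B(x,r)\ge c(n,A)r^n$.

**Corollary B.** We have
$$y\|\varphi\|_q^2\le\int\big(\tfrac{4(n-1)}{n-2}|d\varphi|^2+\mathrm{Scal}\,\varphi^2\big).$$
On a ball of small energy, Hölder's inequality absorbs the last term. By the iteration, (NC) holds for $\mu=|\mathrm{Rm}|^{n/2}dV$ with $\kappa=\kappa(n,y)$.

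For $n=4$, take a Yamabe metric in $[g]$. It satisfies $\int\mathrm{Scal}^2=Y^2\le Y(S^4)^2$. The Chern–Gauss–Bonnet formula $8\pi^2\chi(M)=\int(\frac14|W|^2+\sigma_2)$ then gives
$$\int|\mathrm{Rm}|^2\le C\Big(1+\int|W|^2+\max(0,-\chi(M))\Big).$$
Finally, $\int\sigma_2\ge a_0$ implies $\chi(M)>0$ and $Y^2\ge24a_0$. ∎

**Corollary C.** The Gauss equation gives $|\mathrm{Rm}|^{n/2}\le C(n)|\mathrm{II}|^n$. The Michael–Simon inequality [MS] gives $\|\varphi\|_q^2\le C(n)\int(|d\varphi|^2+|\mathrm{II}|^2\varphi^2)$. Absorbing the last term as before, we find that $\mu=C(n)|\mathrm{II}|^ndV$ satisfies (NC) with $\kappa=\kappa(n)$. ∎

**Corollary D.** Let $\eta=\eta_0(n,v/2)$, and take $\varepsilon\le\eta$. Fix $x$ and $s>0$. By doubling a large compact domain and extending the metric, realize $B(x,(30+1/\eta)s)$ as an open subset of a closed Riemannian manifold.

On that manifold, Proposition 2 applies with $\sigma=\max(s-\eta\,d(\cdot,B(x,20s)),\,s')$, provided $s'>0$ is small enough. It gives $h=s^{-2}g$ on $B(x,10s)$. By Theorem 1(b) and (f),
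$$\mathrm{vol}\,B(x,s)\le Cs^n,\qquad\|\varphi\|_q^2\le C\int(|d\varphi|^2+s^{-2}\varphi^2)$$
for $\varphi$ supported in $B(x,s)$, with $C=C(n,v)$. Letting $s\to\infty$ gives the Euclidean Sobolev inequality $\|\varphi\|_q^2\le C\|d\varphi\|_2^2$.

The gap theorem of [LL] states that a complete noncompact manifold with this Sobolev inequality, this upper volume bound at all points and scales, and $\|\mathrm{Rm}\|_{L^{n/2}}\le\delta(n,C)$ is diffeomorphic to $\mathbb R^n$. Decreasing $\varepsilon$ finishes the proof. This is the only place where a result of [LL] is used. ∎

## References

[AC] M. Anderson, J. Cheeger, *Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded*, Geom. Funct. Anal. 1 (1991).

[BCLS] D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste, *Sobolev inequalities in disguise*, Indiana Univ. Math. J. 44 (1995).

[C] E. Chen, *Convergence of the Ricci flow on asymptotically flat manifolds with integral curvature pinching*, arXiv preprint (2019).

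[CCL] P.-Y. Chan, E. Chen, M.-C. Lee, *Small curvature concentration and Ricci flow smoothing*, arXiv:2102.12840.

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[Ch] J. Cheeger, *Finiteness theorems for Riemannian manifolds*, Amer. J. Math. 92 (1970).

[CHL] P.-Y. Chan, S. Huang, M.-C. Lee, *Manifolds with small curvature concentration*, arXiv:2207.07495.

[CQY] S.-Y. A. Chang, J. Qing, P. Yang, *On a conformal gap and finiteness theorem for a class of four manifolds*, arXiv:math/0508621.

[Ha] R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).

[Ho] R. Hochard, *Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below*, arXiv preprint (2016).

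[JW] W. Jiang, G. Wei, *Finite diffeomorphism theorem for manifolds with lower Ricci curvature and bounded energy*, arXiv:2405.07390.

[K] H. Karcher, *Riemannian center of mass and mollifier smoothing*, Comm. Pure Appl. Math. 30 (1977).

[LL] M.-C. Lee, T.-K. Lee, *Local mollification of metrics with small curvature concentration*, arXiv:2510.12673.

[MS] J. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).

[Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Pt] S. Peters, *Cheeger's finiteness theorem for diffeomorphism classes of Riemannian manifolds*, J. Reine Angew. Math. 349 (1984).

[St] J. Streets, *A concentration-collapse decomposition for $L^2$ flow singularities*, arXiv:1311.0961.

[TV] G. Tian, J. Viaclovsky, *Moduli spaces of critical Riemannian metrics in dimension four*, arXiv:math/0312318.
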